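# Single-Pass Testing of Planarity and Minor-Closed Properties via Two-Tier Sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

We study planarity testing in graph streams. The edges of an $n$-vertex graph are inserted and deleted in an arbitrary order. After one pass, we must tell planar graphs from graphs that remain non-planar after any $\varepsilon$-fraction of their edges is removed. Storing the graph solves the problem in $\tilde O(n)$ space, so the question is whether $o(n)$ space suffices.

Known techniques give a positive answer when the maximum degree is constant. They do not extend to general graphs, where vertices of large degree may touch every edge.

In this work, we remove the degree assumption. Every proper minor-closed property can be tested in a single pass with $n^{1-\Omega_\varepsilon(1)}$ space. The proof has two parts. We first give a tester that inspects only a constant number of random edges and random neighbors, which extends the theorem of Benjamini, Schramm and Shapira to unbounded degrees. We then run this tester on the stream using the two-tier sampling of Azarmehr, Behnezhad and Ferrante. The first part also gives a nearly optimal $\tilde O(\sqrt n)$-query planarity tester for adjacency lists.

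## 1 Introduction

*Minor-closed properties* are the graph properties preserved under deleting vertices and deleting or contracting edges. They include planarity, embeddability in a fixed surface, and bounded treewidth. Testing them is a central problem in sublinear algorithms, and it led to the use of hyperfiniteness and partition oracles in that area.

Formally, a property $\mathcal P$ is *monotone* if it is closed under taking subgraphs. It *excludes a minor* if, for some $t$, no graph in $\mathcal P$ has a $K_t$ minor. Every proper minor-closed property satisfies both conditions. A graph with $m$ edges is *$\varepsilon$-far* from $\mathcal P$ if deleting at most $\varepsilon m$ edges never produces a graph in $\mathcal P$. A *tester* accepts the graphs in $\mathcal P$ and rejects those that are $\varepsilon$-far.

We consider dynamic streams, in which an adversary inserts and deletes edges and the final graph is to be tested. Minor-free graphs have $O(n)$ edges, so $\tilde O(n)$ space is trivial. Huang and Peng [HP19] began the study of testing below this bound. They gave $o(n)$-space testers for connectivity, for cycle-freeness, and for bipartiteness of graphs promised to be planar. Their results do not cover planarity itself.

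> **Question 1.** Can planarity, and more generally every proper minor-closed property, be tested in a single pass with $o(n)$ space, with no assumption on the degrees?

Earlier progress needs an additional assumption.

- **Bounded degree.** Benjamini, Schramm and Shapira [BSS10] proved that minor-closed properties are testable with a constant number of queries, and [HKNO09, LR15, KSS19] improved the constant. Such testers can be run on random-order streams [MMPS17] and, by vertex sampling as in [SSSV25], on adversarial ones.
- **Minor-free input.** If the input is *promised* to exclude a minor, then bipartiteness [CMOS11], subgraph-freeness [CS19] and all monotone properties [EN22] are testable for arbitrary degrees. See [LS21] for further results under this promise. These results do not test the promise itself.
- **Distributed computation.** Planarity of arbitrary graphs can be tested in few rounds [LMR18], with every vertex taking part.

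To our knowledge, neither an $o(n)$-space streaming tester nor a sublinear-query tester was known for planarity of general graphs.

**Our Contribution:** We answer Question 1 affirmatively.

> **Theorem 1.** Let $\mathcal P$ be a monotone property that excludes a minor, and let $\varepsilon>0$. There are a constant $c=c(\mathcal P,\varepsilon)>0$ and a single-pass algorithm for dynamic streams that uses $O(n^{1-c})$ bits and tests $\mathcal P$ with success probability $1-o(1)$.

The exponent must tend to $1$ as $\varepsilon\to0$, since testing cycle-freeness already requires $n^{1-O(\varepsilon)}$ space [HP19]. Our constant $c$ comes from a compactness argument, and we give no explicit bound on it.

The main step is a result in the query model.

> **Theorem 2.** Every such $\mathcal P$ has a tester with success probability at least $0.9$ that makes $O_{\mathcal P,\varepsilon}(1)$ queries on any graph. Each query asks for a uniformly random edge or for a uniformly random neighbor of a vertex.

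**Corollary 3.** With only vertex, degree and neighbor queries, $\mathcal P$ is testable with $\tilde O_{\mathcal P,\varepsilon}(n/\sqrt m)$ queries in expectation.

For $m=\Theta(n)$ this is optimal up to logarithmic factors, because finding a hidden clique on $\sqrt n$ vertices takes $\Omega(\sqrt n)$ queries.

## 2 Technical Overview

### 2.1 Background

We build on the streaming algorithm of Azarmehr, Behnezhad and Ferrante [ABF26] for constraint satisfaction problems. They split each variable into random copies of constant expected degree, and run a local algorithm on the resulting instance without storing it. The local neighborhoods are collected by *two-tier sampling*. Low-degree variables are reached by sampling variables, and high-degree variables by sampling constraints. Each collected neighborhood is weighted by the inverse of its collection probability.

For planarity, the splitting step fails. The graph $K_{2,n}$ is planar, but splitting its two hubs at random gives a subdivided random graph that is far from planar. Deleting the hubs fails too, since it makes $K_{2,n}$ and $K_{3,n}$ identical. Furthermore, we can replace each edge of any graph by many paths of length two, so the relevant structure can occur at any degree scale.

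### 2.2 Our contribution

We keep the two tiers of sampling and replace the reduction. Our target is bounded *treedepth* rather than bounded degree.

The reduction proceeds in rounds. Each round divides the current graph into clusters while cutting few edges. Every cluster has a leader that a short random walk reaches with constant probability from any vertex of the cluster. The round then sets aside the vertices that hold a noticeable share of their cluster's volume, and the next round works on what remains.

For the total loss to be small, round $i$ may cut only an $\varepsilon2^{-i}$-fraction of the edges. Later rounds therefore have larger clusters and may set aside a smaller share of them, so it is not clear that the process ends. We show that a long chain of nested clusters forces a large clique minor. Thus a constant number of rounds exhausts any minor-free graph. On every graph, the edges that are never cut form a subgraph of bounded treedepth.

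Walks inside clusters mix in constant time, so the fate of an edge can be computed from a constant number of random neighbors. The tester estimates the fraction of cut edges and rejects if it is large. Otherwise the graph is close to having bounded treedepth. In that case, being far from $\mathcal P$ implies having many small forbidden subgraphs, and a random exploration finds one.

**Comparison with earlier work.** The streaming simulation is the two-tier sampling of [ABF26], adapted to preserve vertex identities and to allow deletions.

Our clusters are formed by the star contractions of [CHW08], which were also used in [LR15, LMR18]. Chang [Cha23] similarly ignores light links in order to obtain well-connected clusters. Minor-free graphs were already known to be close to bounded treedepth [DS20], and Esperet and Norin [EN22] used this fact for testing. Alternating localization with vertex deletion resembles the splitter game [GKS17] and the Baker game [Dvo20]. Our random rounding is in the style of [SZ99]. Lemma 6.2 is a variant of arguments in [CS19, EN22].

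The new ingredient is a treedepth reduction that can be *evaluated with a constant number of samples on an arbitrary graph*, together with its termination proof.

## 3 Preliminaries & Basic Setup

Throughout, $G=([n],E)$ is a simple graph with $m$ edges. The degree $d(v)$ always refers to $G$, even when we work in a subgraph. For a vertex set $C$, let $\operatorname{vol}(C)=\sum_{v\in C}d(v)$ and $\pi_C(v)=d(v)/\operatorname{vol}(C)$.

**Definition 3.1 (Treedepth).** A graph has treedepth at most $h$ if there is a rooted forest on its vertices, with at most $h$ levels, in which every edge of the graph joins a vertex to one of its ancestors.

**Definition 3.2 (Local algorithm).** Let $\Phi$ be a rooted forest. A *probe* of shape $\Phi$ labels the nodes of $\Phi$ with vertices of $G$, using independent draws. Each root receives a random endpoint of a random edge. Each other node receives a random neighbor of its parent's label. The probe *reveals* the edges formed by the labels of parent–child pairs. A *$Q$-local algorithm* outputs a randomized function of a probe whose shape is fixed and has $Q$ nodes.

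Every node of a probe has label $v$ with probability $d(v)/2m$.

We use the following published results.

**Lemma 3.3 ([Mad67]).** For every $t$ there is an integer $\alpha$ such that every $K_t$-minor-free simple graph has an orientation with out-degrees at most $\alpha$.

**Lemma 3.4 ([Din92]).** Every infinite family of graphs of treedepth at most $h$ contains two graphs, one of which is isomorphic to a subgraph of the other.

**Lemma 3.5 ([Ind01]).** There is a constant $c_0$ with the following property. Let $g:[U]\to[U]$ be $c_0\log(1/\eta)$-wise independent, and let $X\subseteq[U]$ have size at most $\eta U/c_0$. Then each element of $X$ is the unique minimizer of $g$ on $X$ with probability $(1\pm\eta)/|X|$.

### 3.1 The Constants

Fix $\mathcal P$ and $\varepsilon\in(0,1)$. Each parameter below depends only on these and on the parameters listed before it.

- $K_t$ is a minor excluded by $\mathcal P$, and $\alpha$ is given by Lemma 3.3.
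- Round $i$ has error $\varepsilon_i=\varepsilon/2^{i+3}$ and precision $\theta_i=\varepsilon_i/(8\alpha)$. It has $s_i=\lceil4\alpha\ln(2/\varepsilon_i)\rceil$ merge steps.
- $\ell_i$ and $\gamma_i$ are the walk length and hitting probability from Lemma 5.1.
- $\tau_i=\gamma_i^2/(4i^2\ell_i^2)$ is the threshold for setting a vertex aside.
- $R$ is the number of rounds, given by Lemma 5.3.
- $h=t+\lceil\sum_{i\le R}1/\tau_i\rceil$ bounds the treedepth.
- $Q$ is the size of the probe used by the tester of Section 6.

For the streaming algorithm, let $M=\alpha n$, and let $p$ be the least power of two that is at least $M^{-1/(2Q+5)}$.

## 4 Simplifying the Input

We assume that $n$ exceeds a sufficiently large constant, since smaller graphs can be read completely. We also assume that $m\ge1$ and that $\mathcal P$ contains all edgeless graphs. If the latter fails, then $\mathcal P$ contains no large graph and we can always reject.

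**Observation 4.1.** In the streaming setting, given Theorem 2, we may assume that $pM<m\le M$.

*Proof.* A counter gives $m$. If $m>M$, then $G\notin\mathcal P$ by Lemma 3.3, and we reject. In parallel, we keep a sparse recovery sketch of capacity $pM$ (Proposition A.3). If $m\le pM$, it returns $G$. We then run the tester of Theorem 2 on $G$ a logarithmic number of times and output the majority answer. ∎

## 5 Treedepth Reduction via Offline Clustering

We now describe the reduction with full access to $G$. Round $i$ works on a subgraph $G_i$. For distinct clusters $C$ and $C'$, let $w(C,C')$ be the number of edges of $G_i$ between them, and put
$$\nu_C(C')=w(C,C')/\operatorname{vol}(C).$$

> **Algorithm 1: Offline Reduction**
>
> Let $G_1$ be $G$ without its isolated vertices. For $i=1,\dots,R$:
>
> 1. Make every vertex of $G_i$ a cluster and its own leader.
> 2. Perform $s_i$ *merge steps*, each as follows.
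>    - Draw $\xi$ uniformly from $[0,\theta_i]$. Each cluster $C$ gives every other cluster $C'$ the score $\lfloor(\nu_C(C')-\xi)/\theta_i\rfloor$.
>    - If its largest score is at least $1$, then $C$ points to a cluster attaining that score. Ties go to the smallest leader.
>    - Each leader flips a fair coin. Every tails cluster that points to a heads cluster joins it and adopts its leader.
> 3. Perform a *retirement step*. Draw $\tau$ uniformly from $[\tau_i,2\tau_i]$. In each cluster $C$, every vertex $u$ with $\pi_C(u)\ge\tau$ retires.
> 4. *Discard* the edges of $G_i$ between different clusters. *Keep* the other edges of $G_i$ that have a retired endpoint. The remaining edges and the unretired vertices form $G_{i+1}$.
>
> Discard the edges of $G_{R+1}$. Return the graph $G^*$ of kept edges.

A *round-$i$ cluster* is a cluster present at the retirement step of round $i$. Clusters are connected in $G_i$. Consequently, each round-$(i+1)$ cluster consists of unretired vertices of a single round-$i$ cluster.

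For a cluster $C$ at any point of round $i$, define a walk $P_C$ on $C$. From a vertex $u$, it stays put with probability $1/2$. Otherwise it draws a random neighbor $u'$ of $u$ in $G$. It moves to $u'$ if $uu'$ is an edge of $G_i[C]$, and stays put if not. This walk is reversible with stationary distribution $\pi_C$.

**Lemma 5.1.** There are integers $1\le\ell_1\le\ell_2\le\cdots$ and reals $1\ge\gamma_1\ge\gamma_2\ge\cdots>0$, depending only on $t$ and $\varepsilon$, with the following property. For every graph $G$, every cluster $C$ arising in round $i$, and every $u\in C$,
$$P_C^{\ell_i}(u,\operatorname{leader}(C))\ge\gamma_i .$$

*Proof.* If the bound holds for some length and all starting vertices, then it holds for all greater lengths, by conditioning on the initial steps. It therefore suffices to find a pair $(\ell,\gamma)$ for each merge step, and then take running maxima and minima. For singletons, take $(1,1)$.

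Suppose that $(\ell,\gamma)$ works before a merge step. Let $C^+$ be formed when clusters $C_1,C_2,\dots$ (possibly none) join $C_0$, and let $z$ be the leader of $C_0$. For every $a\ge0$ and all $u,u'\in C_a$,
$$P_{C^+}(u,u')\ge\tfrac12P_{C_a}(u,u'). \tag{1}$$
Indeed, the off-diagonal entries agree, and the diagonal entries of $P_{C^+}$ are at least $1/2$.

Choose $k$ with $(1-\gamma)^k\le\theta_i/4$, and let $u\in C_a$ with $a\ge1$. By Proposition A.1, after $k\ell$ steps of $P_{C_a}$ from $u$, the distribution is within total variation distance $\theta_i/4$ of $\pi_{C_a}$. Since $C_a$ pointed to $C_0$, we have $\nu_{C_a}(C_0)\ge\theta_i$. So one step of $P_{C^+}$ enters $C_0$ with probability at least $\theta_i/2$ from $\pi_{C_a}$, and at least $\theta_i/4$ from the actual distribution. From any vertex of $C_0$, another $\ell$ steps of $P_{C_0}$ end at $z$ with probability at least $\gamma$. By (1),
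$$P_{C^+}^{(k+1)\ell+1}(u,z)\ge2^{-(k+1)\ell}\gamma\theta_i/4 .$$
For $u\in C_0$, inequality (1) directly gives the larger bound $2^{-(k+1)\ell-1}\gamma$. ∎

By stationarity,
$$\pi_C(\operatorname{leader}(C))\ge\gamma_i\ge2\tau_i. \tag{2}$$
In particular, the leader of every round-$i$ cluster retires.

Next, we show that each round loses few edges.

**Lemma 5.2.** If $G$ is $K_t$-minor-free, then round $i$ discards at most $\varepsilon_im$ edges in expectation.

*Proof.* Let $W$ and $W'$ be the numbers of edges of $G_i$ between different clusters before and after a merge step. Contracting the clusters gives a minor of $G$. Orienting this minor by Lemma 3.3 shows that
$$W\le\alpha\sum_C\max_{C'}w(C,C').$$

Let $w_C$ be the number of edges from $C$ to the cluster it points to, with $w_C=0$ if there is none. The scoring rule gives
$$w_C\ge\max_{C'}w(C,C')-2\theta_i\operatorname{vol}(C).$$
Hence $\sum_Cw_C\ge W/\alpha-4\theta_im$.

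A cluster joins its target with probability $1/4$, and its $w_C$ edges then become internal. These edge sets are disjoint for different joining clusters. Therefore, conditioned on the past,
$$\mathbb E[W']\le\Bigl(1-\frac1{4\alpha}\Bigr)W+\theta_im.$$
After $s_i$ steps, the expectation is at most $e^{-s_i/(4\alpha)}m+4\alpha\theta_im\le\varepsilon_im$. ∎

We now prove that the process ends.

**Lemma 5.3.** There is $R=R(t,\varepsilon)$ such that, if $G$ is $K_t$-minor-free, then $G_{R+1}$ has no vertices, for every outcome of the random choices.

*Proof.* Suppose that a vertex survives $r$ rounds. Let $C_1\supseteq\dots\supseteq C_r$ be its clusters in these rounds, with leaders $v_1,\dots,v_r$. The leaders are distinct, since $v_i$ retires in round $i$.

**Constructing paths.** For all $j<i\le r$, we construct a path $\Gamma_{j,i}$ in $G[C_j]$ from $v_i$ to $v_j$ with at most $\ell_j$ edges. We proceed in increasing order of $i$.

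Let $Y_i$ be the set of vertices of $C_i$ that do not retire in round $i$ and that lie on some $\Gamma_{j',i'}$ with $i'<i$. There are at most $i^2/2$ such paths, each with at most $2\ell_i$ vertices, so $|Y_i|\le i^2\ell_i$. By (2), every $y\in Y_i$ satisfies
$$d(y)<2\tau_i\operatorname{vol}(C_i)\le2\tau_id(v_i)/\gamma_i.$$

Run $P_{C_j}$ from $v_i\notin Y_i$ for $\ell_j$ steps. By reversibility, the walk is at $y$ at any given time with probability at most $d(y)/d(v_i)$. It therefore visits $Y_i$ with probability at most
$$i^2\ell_i\cdot\ell_i\cdot\frac{2\tau_i}{\gamma_i}=\frac{\gamma_i}2<\gamma_j .$$
It ends at $v_j$ with probability at least $\gamma_j$. So some walk ends at $v_j$ and avoids $Y_i$. Let $\Gamma_{j,i}$ be a path contained in that walk.

The paths have the following property.

> (∗) If a vertex lies on both $\Gamma_{j,i'}$ and $\Gamma_{j,i}$, where $i'<i$, then it lies on no path $\Gamma_{k,l}$ with $k>i$.

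Indeed, such a vertex is not in $Y_i$, so it is not an unretired vertex of $C_i$. Hence it is not in $C_k$ for any $k>i$.

**Compactness.** An *$r$-system* consists of distinct vertices $v_1,\dots,v_r$ and paths $\Gamma_{j,i}$ from $v_i$ to $v_j$, for $j<i\le r$, such that:

- $\Gamma_{j,i}$ has at most $\ell_j$ edges;
- property (∗) holds;
- the union of the paths is $K_t$-minor-free.

For each $r$, there are finitely many $r$-systems up to isomorphism, and each restricts to an $(r-1)$-system. If systems exist for all $r$, then König's lemma gives an infinite system in which every finite subgraph is $K_t$-minor-free. We show that this is impossible. We can then take $R$ to be any $r$ for which no $r$-system exists.

**Finding a minor.** We construct indices $j_1<\dots<j_t$, infinite sets $\mathbb N=I_0\supseteq I_1\supseteq\dots\supseteq I_t$, and vertices $z_1,\dots,z_t$. Start with $j_1=1$.

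Given $j_a$ and $I_{a-1}$, consider the paths $\Gamma_{j_a,i}$ with $i\in I_{a-1}$ and $i>j_a$. Their sizes are bounded. By Proposition A.2, infinitely many of them pairwise intersect in exactly the same finite vertex set $X$, which contains $v_{j_a}$. Drop the finitely many indices $i$ with $v_i\in X$. For infinitely many of the remaining indices, the first vertex of $X$ on the path from $v_i$ is the same. Call this vertex $z_a$, and call this set of indices $I_a$.

For $i\in I_a$, let $L_a(i)$ be the part of $\Gamma_{j_a,i}$ strictly before $z_a$. It is connected, contains $v_i$, and has a neighbor $z_a$. For fixed $a$, these sets are pairwise disjoint.

Choose $j_{a+1}$ larger than the two smallest elements of $I_a$. By (∗), $z_a$ lies on none of the paths used in later steps. Thus $z_1,\dots,z_t$ are distinct.

For $i\in I_t$, put $B_i=\bigcup_{a\le t}L_a(i)$. This set is finite and connected, and it contains a neighbor of every $z_a$. Each vertex lies in at most $t$ of the sets $B_i$, so any finite set meets only finitely many of them. We can therefore greedily choose $t$ pairwise disjoint sets $B_i$ that avoid $z_1,\dots,z_t$. Together with the $z_a$, they form a $K_{t,t}$ minor. Contracting a perfect matching of $K_{t,t}$ gives $K_t$, a contradiction. ∎

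Let $\kappa(G)$ be the expected fraction of edges discarded by Algorithm 1.

**Lemma 5.4.** For every graph $G$, the graph $G^*$ has treedepth at most $h$. If $G$ is $K_t$-minor-free, then $\kappa(G)\le\varepsilon/8$.

*Proof.* The second claim follows from Lemmas 5.2 and 5.3, since $\sum_i\varepsilon_i\le\varepsilon/8$.

For the first claim, give each vertex $v$ a list $A(v)$. It contains the vertices that retire from the round-1 cluster of $v$, then those that retire from its round-2 cluster, and so on. Each group is in increasing order. The list is cut off at $v$, and $v$ is appended if it never retires. At most $1/\tau_i$ vertices retire from a round-$i$ cluster, so $|A(v)|\le h$.

Clusters are nested, so $A(u)$ is a prefix of $A(v)$ whenever $u\in A(v)$. The lists are therefore the root paths of a rooted forest. Consider an edge kept in round $i$. Its retiring endpoint (the smaller one, if both retire) is in the list of its other endpoint, as required. ∎

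## 6 The Local Tester

We first show that $\kappa(G)$ can be estimated from a probe of constant size.

**Lemma 6.1.** For every $\eta>0$, there is a local algorithm of constant size that, on every graph $G$, outputs $1$ with probability $\kappa(G)\pm\eta$.

*Proof.* Index the coins of Algorithm 1 by the step and the name of the leader. The *state* of a vertex after a step records the leaders it has had after all steps so far, and whether and when it has retired. The states of two adjacent vertices determine whether their edge is in the current graph and whether they share a cluster. The final states determine whether the edge is discarded.

We prove the following statement by induction on the step $s$.

> For every $\eta>0$, there are a finite rooted tree and a rule with this property. Fix any $G$ and any non-isolated vertex $v$. Given a probe of that shape with root label $v$, and given the random choices of Algorithm 1, the rule outputs the state of $v$ after step $s$ with probability at least $1-\eta$.

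The probability is over both the probe and the choices of Algorithm 1. Before the first step there is nothing to prove.

Let step $s$ belong to round $i$, and suppose for now that all states before this step are known. If $v$ has already retired, its state is known. Otherwise, let $C$ be its cluster, and take a small $\eta'<\theta_i/4$.

By Lemma 5.1 and Proposition A.1, there is a constant $L$ such that $L$ steps of $P_C$ from $v$ end within total variation distance $\eta'$ of $\pi_C$. Run $K$ independent such walks, and draw one more random neighbor from the endpoint of each. Form the following estimates.

- Estimate $\pi_C(v)$ by the fraction of walks that end at $v$.
- Estimate $\nu_C(C')$ by the fraction of final draws that cross an edge of $G_i$ into $C'$.

Each estimate has bias at most $\eta'$. The variances sum to at most $2/K$, because the events for different $C'$ are disjoint. For $K\ge2/\eta'^3$, all estimates are within $2\eta'$ of the true values except with probability $\eta'$.

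Carry out step $s$ with these estimates. The number $\tau$ or $\xi$ drawn in this step is independent of the true values. So, when the estimates are accurate, an error requires one of the following events.

- In a retirement step, $\tau$ is within $2\eta'$ of $\pi_C(v)$. This has probability at most $4\eta'/\tau_i$.
- In a merge step, some $C'$ has $\nu_C(C')\ge\theta_i/2$, and $\nu_C(C')-\xi$ is within $2\eta'$ of a multiple of $\theta_i$. At most $2/\theta_i$ clusters satisfy the first condition, so this has probability at most $8\eta'/\theta_i^2$. All other clusters have true and estimated scores at most $0$.

Choose $\eta'$ so that the total error probability is at most $\eta/2$.

It remains to supply the earlier states. All the neighbor draws above can be taken from a probe on the complete tree $T$ of depth $L+1$ and branching $K(L+1)$, using a fresh child for each draw. The labels of $T$ are independent of the choices of Algorithm 1. At each node of $T$, attach the tree given by the induction hypothesis for step $s-1$ and error $\eta/(2|T|)$. With probability at least $1-\eta/2$, all the resulting states are correct, and the rule then performs exactly the experiment above. This completes the induction.

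Finally, apply the rule for the last step, with error $\eta/2$, to both endpoints of a random edge. Output $1$ if the computed states say that the edge is discarded. The rule reads only the numbers $\xi$ and $\tau$ and the coins of vertices that appear in the probe. The local algorithm can therefore draw all of these itself. ∎

Next, we find small subgraphs. Only the subgraph $G^*$ is assumed to have bounded treedepth, and the probe does not need to know $G^*$.

**Lemma 6.2.** For all $k,h$ and $\delta>0$, there is a finite probe shape with the following property. Let $H$ have at most $k$ vertices, none of them isolated. Suppose that a subgraph $G^*$ of $G$ has treedepth at most $h$ and contains $\delta m$ edge-disjoint copies of $H$. Then the probe reveals a copy of $H$ with probability at least $0.9$.

*Proof.* Fix a forest witnessing the treedepth of $G^*$, and count each vertex as its own ancestor. We use one fact repeatedly:

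> (†) If a connected subgraph of $G^*$ has all its vertices at depth at least $\lambda$, then they share their ancestor at depth $\lambda$.

This holds along each edge, and hence along each path.

**Cleaning the copies.** View the copies as embeddings $\phi:V(H)\to V(G)$. Color each vertex of $G$ with a random vertex of $H$. Retain the copies in which $\phi(x)$ has color $x$ for every $x$. Among them, retain those with the most common depth pattern $\lambda(x)=\operatorname{depth}(\phi(x))$. For some coloring, at least $4\beta m$ copies remain, where $\beta=\delta(kh)^{-k}/4$.

While some vertex $v$ lies in at least one but fewer than $\beta d(v)$ remaining copies, remove those copies. This removes at most $2\beta m$ copies in total, so at least $2\beta m$ remain.

Let $V_x$ be the set of images of $x$ in the remaining copies. The sets $V_x$ are disjoint. Edge-disjointness of the copies gives two facts.

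- A root label lies in $V_x$ with probability at least $\beta$.
- If $xy\in E(H)$ and $v\in V_x$, then a random neighbor of $v$ is, with probability at least $\beta$, a neighbor in $G^*$ that lies in $V_y$. Call such a draw a *successful move* to $V_y$.

**Finding a copy.** Let $X\subseteq V(H)$ be connected. By (†), it has a unique vertex $x_0$ that minimizes $\lambda$. We claim that, starting from any $v\in V_x$ with $x\in X$, a sequence of at most $3k|X|$ successful moves reveals a copy $\psi$ of $H[X]$ such that:

- $\psi(y)\in V_y$ for all $y\in X$;
- every $\psi(y)$ has the same ancestor at depth $\lambda(x_0)$ as $v$.

We use induction on $|X|$. First follow a path in $H[X]$ from $x$ to $x_0$, arriving at some $u\in V_{x_0}$. By (†), $u$ is the ancestor of $v$ at depth $\lambda(x_0)$. Set $\psi(x_0)=u$.

For each component $X'$ of $H[X]-x_0$, move from $u$ to $V_{x'}$, where $x'\in X'$ is adjacent to $x_0$. Apply the induction hypothesis to $X'$ from the vertex reached. That vertex is a descendant of $u$, and all depths in $X'$ exceed $\lambda(x_0)$. So every vertex of $\psi(X')$ is a descendant of $u$.

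Finally, for each $y\in X$ adjacent to $x_0$, move from $\psi(y)$ to $V_{x_0}$. The vertex reached is the ancestor of $\psi(y)$ at depth $\lambda(x_0)$, so it equals $u$. This reveals the edge $\psi(y)\psi(x_0)$. Outside the recursive calls we made at most $3k$ moves, which proves the claim.

Apply the claim to each component of $H$, starting from a separate root. A probe consisting of $k$ complete trees, each of depth and branching $3k^2$, supplies all the draws. They all succeed with probability at least $\beta^{3k^2+k}$. Taking enough independent copies of this shape proves the lemma. ∎

Let $\mathcal O$ be the set of subgraph-minimal graphs that have treedepth at most $h$ and are not in $\mathcal P$. It is finite by Lemma 3.4, and it is nonempty because $h\ge t$. Let $k$ be the largest number of vertices of a member of $\mathcal O$. Let $\mathcal O'$ be obtained by deleting the isolated vertices from each member.

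Since $n\ge k$, an $n$-vertex graph containing a member of $\mathcal O'$ is not in $\mathcal P$. Conversely, a graph of treedepth at most $h$ that contains no member of $\mathcal O'$ is in $\mathcal P$.

> **Algorithm 2: Local Tester**
>
> 1. Average independent runs of Lemma 6.1 to estimate $\kappa(G)$ within $\varepsilon/8$, with probability at least $0.9$. Reject if the estimate exceeds $\varepsilon/4$.
> 2. Draw the probe of Lemma 6.2 with $\delta=\varepsilon/(2k^2|\mathcal O'|)$. Reject if it reveals a member of $\mathcal O'$.
> 3. Otherwise, accept.

**Proof of Theorem 2.** Algorithm 2 is $Q$-local for a constant $Q$.

If $G\in\mathcal P$, then $\kappa(G)\le\varepsilon/8$ by Lemma 5.4. So Step 1 passes with probability at least $0.9$, and Step 2 always passes.

Now let $G$ be $\varepsilon$-far from $\mathcal P$. If $\kappa(G)>\varepsilon/2$, then Step 1 rejects with probability at least $0.9$. Otherwise, some outcome $G^*$ of Algorithm 1 omits at most $\varepsilon m/2$ edges. Take a maximal collection of edge-disjoint copies of members of $\mathcal O'$ in $G^*$. Deleting their edges from $G^*$ leaves a graph in $\mathcal P$, so together they have more than $\varepsilon m/2$ edges. Hence some member of $\mathcal O'$ has at least $\delta m$ edge-disjoint copies in $G^*$. By Lemma 6.2, Step 2 rejects with probability at least $0.9$. ∎

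**Proof of Corollary 3.** Eden and Rosenbaum [ER18] sample an edge, each with probability $(1\pm\eta)/m$, using $\tilde O(n/\sqrt{\eta m})$ vertex, degree and neighbor queries in expectation. Use their algorithm with $\eta=1/(100Q)$ for the roots of the probe. Each other node takes one degree query and one neighbor query. The success probability changes by at most $0.01$. ∎

## 7 Streaming Implementation

We now simulate an arbitrary $Q$-local algorithm $\mathcal A$, with probe shape $\Phi$, in one pass. Set
$$N=p^{-(Q+1)},\qquad\rho=p^{Q+2}.$$
By Observation 4.1 and the inequality $M\ge p^{-(2Q+5)}$,
$$\frac1{\rho m}\le p^{Q+2}. \tag{3}$$

Let $U$ be the least power of two that is at least $n^6$, and identify vertex pairs with elements of $[U]$. For each $j\in[N]$ and each node $x$ of $\Phi$, independently choose a hash function $g_{j,x}:[U]\to[U]$ as in Lemma 3.5, with $\eta=n^{-3}$.

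These functions define $N$ independent *hashed probes*. In probe $j$, a root $x$ receives a random endpoint of the edge that minimizes $g_{j,x}$. A non-root node $x$ whose parent has label $v$ receives the other endpoint of the edge at $v$ that minimizes $g_{j,x}$. Ties are broken in a fixed order.

A non-root node $x$ is *missed* in probe $j$ if every edge $e$ at its parent's label has $g_{j,x}(e)>\rho U$. Let $D_j$ be the set of labels of parents of missed nodes. Then $|D_j|\le Q$.

> **Algorithm 3: Streaming Estimator**
>
> 1. Choose a set $S$ that contains each vertex with probability $p$, using a $2Q$-wise independent hash function.
> 2. During the stream, keep a sparse recovery sketch of capacity $\sqrt p\,M$ for the set $F$ consisting of:
>    - *edge tier:* the edges $e$ with $g_{j,x}(e)\le\rho U$ for some $j$ and $x$;
>    - *vertex tier:* the edges with an endpoint in $S$.
> 3. Recover $F$, and compute each hashed probe from the roots downward. Abandon a probe if the parent of a missed node has a label outside $S$.
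> 4. If probe $j$ was abandoned, set $Z_j=0$. Otherwise, let $b_j\in\{0,1\}$ be the output of $\mathcal A$ on it, with fresh coins, and set $Z_j=b_j\,p^{-|D_j|}$.
> 5. Return $Z=\frac1N\sum_jZ_j$.

### 7.1 Analysis of the Streaming Algorithm

**Lemma 7.1.** Algorithm 3 uses $\tilde O(n^{1-1/(4Q+10)})$ bits. With probability $1-O(\sqrt p)$, its output is within $0.1$ of the probability that $\mathcal A$ outputs $1$.

*Proof.* **Space.** We have
$$\mathbb E|F|\le NQ\rho m+2pm\le(Q+2)pM.$$
By Markov's inequality, $F$ exceeds the capacity with probability $O(\sqrt p)$. The sketch takes $O(\sqrt pM\log n)$ bits. The hash functions take $O(NQ\log^2n)$ bits, and $N\le\sqrt M$. The probes can be processed one at a time.

**Recovering the probes.** By pairwise independence and Chebyshev's inequality, a fixed set of $s$ edges has no edge with $g_{j,x}\le\rho U$ with probability at most $1/(\rho s)$. By (3), the minimizing edges for all roots therefore lie in $F$, except with probability $NQ/(\rho m)\le Qp$.

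Consider a non-root node whose parent's label $v$ is known. The set $F$ shows whether the node is missed. If it is not missed, its minimizing edge is in the edge tier. If it is missed and $v\in S$, then all edges at $v$ are in the vertex tier, so the minimizing edge can again be found. Thus, outside the two failure events above, the algorithm computes
$$Z_j=b_j\,\mathbf 1[D_j\subseteq S]\,p^{-|D_j|}.$$
We analyze these variables, defining $b_j$ for all $j$. The pairs $(b_j,D_j)$ are independent of one another and of $S$.

**Expectation.** By Lemma 3.5, a hashed probe is within total variation distance $Qn^{-3}$ of a true probe. Averaging over $S$ gives $\mathbb E[Z_j]=\mathbb E[b_j]$. This is within $Qn^{-3}$ of the probability that $\mathcal A$ outputs $1$.

**Variance.** A given node of a hashed probe has a non-isolated label $v$ with probability at most $d(v)/2m+Qn^{-3}\le d(v)/m$. A given child of that node is then missed with probability at most $1/(\rho d(v))$, since the child has its own hash function. The degree cancels, so for every vertex $v$,
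$$\Pr[v\in D_j]\le\frac Q{\rho m}.$$
For $j\ne j'$, it follows that $D_j$ and $D_{j'}$ intersect with probability at most $Q^2/(\rho m)$.

By the $2Q$-wise independence of $S$,
$$\mathbb E_S[Z_jZ_{j'}]=b_jb_{j'}\,p^{-|D_j\cap D_{j'}|}.$$
Hence $\operatorname{Var}(Z_j)\le p^{-Q}$. For $j\ne j'$, inequality (3) gives
$$\operatorname{Cov}(Z_j,Z_{j'})\le\frac{p^{-Q}Q^2}{\rho m}\le Q^2p^2 .$$
Therefore $\operatorname{Var}(Z)\le p^{-Q}/N+Q^2p^2=p+Q^2p^2$. Chebyshev's inequality completes the proof. ∎

**Proof of Theorem 1.** Apply Observation 4.1, and run Algorithm 3 with Algorithm 2 as $\mathcal A$, where output $1$ means acceptance. Algorithm 2 needs $O(\log n)$ bits of working space. Its real random numbers are compared with only finitely many values, so constant precision changes its acceptance probability by less than $0.01$.

Accept if $Z\ge1/2$. By Theorem 2 and Lemma 7.1, the answer is correct with probability $1-o(1)$. The total space is $O(n^{1-c})$ for $c=1/(4Q+11)$. ∎

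## A Standard Lemmas

**Proposition A.1 (Doeblin's bound).** Let $P$ be a finite Markov chain with stationary distribution $\pi$. Suppose that $P^\ell(u,z)\ge\gamma$ for a fixed state $z$ and all states $u$. Then $P^{k\ell}(u,\cdot)$ is within total variation distance $(1-\gamma)^k$ of $\pi$.

*Proof.* Couple the chain with a stationary copy so that, in each block of $\ell$ steps, both end at $z$ with probability at least $\gamma$. Once they meet, keep them together. ∎

**Proposition A.2 (Infinite sunflowers).** Every infinite sequence of sets of size at most $s$ has an infinite subsequence whose pairwise intersections are all equal.

*Proof.* Use induction on $s$, the case $s=0$ being trivial. If some element lies in infinitely many of the sets, restrict to those sets, remove the element, and apply the induction hypothesis. Otherwise, greedily choose pairwise disjoint sets. ∎

**Proposition A.3 (Sparse recovery).** Let a subset of a universe of size $\operatorname{poly}(n)$ be given by insertions and deletions. With $O(s\log n)$ bits, one can return the final set if it has at most $s$ elements, and report failure otherwise.

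*Proof.* Maintain the size of the set and its first $s$ power sums, modulo a prime larger than the universe size. If the final size is at most $s$, Newton's identities give the polynomial whose roots are the elements of the set. ∎
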